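\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{mathtools,amsfonts,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\usepackage[algo2e,ruled,linesnumbered]{algorithm2e}

\newcommand{\E}{\operatorname*{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ind}[1]{\mathbf{1}\left[#1\right]}

\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}

\title{Semirandom Planted CSPs Below the $n^{k/2}$ Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study planted constraint satisfaction problems in which the constraint hypergraph is worst-case and only the literal patterns are random. For arity $k$, such instances can be solved in polynomial time given $\tilde O(n^{k/2})$ constraints. With fewer constraints, a trade-off between density and running time is known for refutation and for fully random planted instances, but it has remained open for semirandom planted instances.

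We establish this trade-off. Given $\tilde O(n(n/\ell)^{k/2-1})$ constraints on an \emph{arbitrary} hypergraph, our algorithm satisfies a $1-o(1)$ fraction of them in time $n^{O(\ell)}$. For XOR constraints, it succeeds even if an adversary controls a random $49\%$ of the right-hand sides. The proof is a general reduction from decoding to refutation, built on the dominant-set analysis of Basis Pursuit by Kong, Qiao and Sen. The same reduction recovers all but a vanishing fraction of the codeword in time $2^{O(n/\log\log n)}$ for \emph{every} binary linear code of dimension $n$ and length $n^{c}$, $c>1$. This matches Lyubashevsky's running time for random codes.
\end{abstract}

\section{Introduction}
Random constraint satisfaction problems (CSPs) become easier as they become denser. With $n$ variables, arity $k$ and $\tilde O(n(n/\ell)^{k/2-1})$ constraints, a random instance can be refuted in time $n^{O(\ell)}$~\cite{RRS17}, and a random planted instance can be solved in the same time~\cite{FPV15,BHLM25}. Semirandom models ask whether these algorithms need the hypergraph of constraints to be random. For refutation they do not: the whole trade-off holds on every hypergraph, provided that the literals are negated at random~\cite{GKM22,HKM23}.

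This work concerns the search problem. Guruswami, Hsieh, Kothari and Manohar~\cite{GHKM23} solved semirandom planted CSPs at the polynomial-time end of the trade-off, with $\tilde O(n^{k/2})$ constraints. To our knowledge, the rest of the trade-off has remained open.

The difficulty is already present for noisy linear equations over $\F_2$. On an arbitrary hypergraph, the individual variables may not be identifiable, so it is natural to denoise the equations instead. Denoising $99\%$ of them is not enough, since it is NP-hard to beat a random assignment on a $99\%$-satisfiable system~\cite{Has01}. To apply Gaussian elimination, we need a large \emph{known} set of equations on which we make \emph{no} mistakes.

Kong, Qiao and Sen~\cite{KQS23} studied a real analogue, in which a vector from an arbitrary subspace is corrupted at random locations. They showed that $\ell_1$ minimization errs only if the corrupted set is \emph{dominant}, that few dominant sets can be pairwise disjoint, and hence that a random set is rarely dominant. We carry this argument from subspaces to semidefinite relaxations, where it produces the required set of equations.

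\subsection{Problem Setup}
\paragraph{Notations.} We write $[m]=\{1,\ldots,m\}$, and $\log$ is the natural logarithm. The letter $\sigma$ always denotes a vector of independent uniform signs. For a sign vector $v$ and an index set $I$, we write $v_I=\prod_{i\in I}v_i$, while $v|_I$ is the restriction of $v$ to $I$. The arity $k\ge2$ is a constant, and $\tilde O(\cdot)$ hides polylogarithmic factors.

\begin{problem}[Decoding under Randomly Located Corruption]\label{prob:xor}
We are given arbitrary vectors $a_1,\ldots,a_m\in\F_2^n$ and a number $\rho\in(0,1/2]$. Each $i\in[m]$ is placed in a hidden set $S$ independently, with probability at most $(1-\rho)/2$. An adversary who sees $S$ chooses $x^*\in\F_2^n$ and reveals $y\in\{\pm1\}^m$, where $y_i$ equals $c_i\coloneqq(-1)^{\langle a_i,x^*\rangle}$ for every $i\notin S$. We say that an algorithm \emph{loses $u$ equations} if it outputs a set $G\subseteq[m]$ of size at least $m-u$ and a vector $\hat x$ such that $\langle a_i,\hat x\rangle=\langle a_i,x^*\rangle$ for all $i\in G$.
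\end{problem}

Some loss is necessary, because an equation outside the span of the others cannot be corrected. Independent bit flips, at equal or unequal rates, are a special case of Problem~\ref{prob:xor}. The next problem is the model of~\cite{GHKM23}.

\begin{problem}[Semirandom Planted CSP]\label{prob:csp}
Fix a predicate $P\colon\{\pm1\}^k\to\{0,1\}$ and arbitrary $k$-tuples $C_1,\ldots,C_m$, each consisting of distinct elements of $[n]$. An assignment $x^*\in\{\pm1\}^n$ and a distribution $Q$ on $P^{-1}(1)$ are arbitrary and unknown. For each $i$, draw $v^{(i)}\sim Q$ independently and set $b^{(i)}=v^{(i)}\odot x^*|_{C_i}$, where $\odot$ is the entrywise product. Given $P$ and the pairs $(C_i,b^{(i)})$, find an assignment $x$ that satisfies almost all of the constraints $P(b^{(i)}\odot x|_{C_i})=1$.
\end{problem}

\subsection{Our Results}
Our first result concerns sparse equations. Repeated equations are allowed.

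\begin{theorem}\label{thm:xor}
In Problem~\ref{prob:xor}, suppose that every $a_i$ has at most $k$ nonzero entries. For all $2k\le\ell\le n$ and $\delta\in(0,1)$, there is an algorithm that runs in time $n^{O(\ell)}\poly(m/(\rho\delta))$ and, with probability at least $1-\delta$, loses
\[
O_k\left(\rho^{-5}\cdot n\left(\frac n\ell\right)^{k/2-1}\log\frac{2n}{\ell}\,\log^2\frac{m}{\rho\delta}\right)
\]
equations.
\end{theorem}

This gives the full trade-off for every Boolean predicate.

\begin{theorem}\label{thm:csp}
There is a constant $A_k$ with the following property. Let $2k\le\ell\le n$ and $\eps\in(0,1)$, and suppose that in Problem~\ref{prob:csp} we have $m\ge2$ and
\[
m\ge A_k\,\eps^{-6}\cdot n(n/\ell)^{k/2-1}\log^3m .
\]
Then an algorithm running in time $n^{O(\ell)}\poly(m)$ satisfies at least $(1-\eps)m$ constraints, with probability at least $1-1/m$.
\end{theorem}

For example, semirandom planted 3-SAT with $n^{1.4}$ clauses is solved up to an $o(1)$ fraction of the clauses in time $\exp(\tilde O(n^{0.2}))$. Up to logarithmic factors, the density in Theorem~\ref{thm:csp} matches the bound known for random hypergraphs~\cite{BHLM25}. It is also the density below which Sum-of-Squares of degree $\ell$ cannot refute random $k$-XOR~\cite{KMOW17}.

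Our method also applies to equations that are not sparse.

\begin{theorem}\label{thm:dense}
Fix $c>1$ and $\rho\in(0,1/2]$, and let $m=\lceil n^c\rceil$. There is an algorithm for Problem~\ref{prob:xor} that runs in expected time $2^{O(n/\log\log n)}$ and, for every choice of $a_1,\ldots,a_m$, loses $m\cdot2^{-\Omega(\sqrt{\log n}/\log\log n)}$ equations with probability at least $1-1/m$.
\end{theorem}

In particular, the codeword is recovered exactly whenever the code has constant relative distance. By uniform convergence over the $2^n$ parities, Theorem~\ref{thm:dense} also gives a proper learner for noisy parities that uses $n^c$ samples from an arbitrary distribution.

All three theorems follow from one reduction. Let $\T\subseteq\F_2^n$ contain $0,a_1,\ldots,a_m$, and define
\[
\K=\K(\T)\coloneqq\left\{f\colon\T+\T\to\R\ :\ f(0)=1,\ \ \big(f(u+v)\big)_{u,v\in\T}\succeq0\right\}.
\]
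This convex set contains every character $u\mapsto(-1)^{\langle u,x\rangle}$. When $\T$ is the Hamming ball of radius $\ell$, it is the Sum-of-Squares relaxation of degree $2\ell$.

\begin{definition}[Refutable set]\label{def:refutable}
A set $B\subseteq[m]$ is \emph{$\eps$-refutable} if there is a probability vector $\alpha$ on $B$ such that
\[
\E_\sigma\ \max_{f\in\K}\ \sum_{i\in B}\alpha_i\sigma_if(a_i)\le\eps .
\]
\end{definition}

\begin{theorem}[Decoding from refutation]\label{thm:main}
In Problem~\ref{prob:xor}, suppose that we are given a set $\T$ for which every $B\subseteq[m]$ of size at least $m_0$ is $(\rho/2000)$-refutable. Then Algorithm~\ref{algo:main} runs in time $\poly(|\T|,n,m/(\rho\delta))$ and, with probability at least $1-\delta$, loses $O\big(\frac{m_0}{\rho}\log^2\frac m{\rho\delta}\big)$ equations. Moreover, its set $G$ is chosen without looking at $y$.
\end{theorem}

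\section{An Overview of Our Approach}
\subsection{From Refutation to Decoding}
\paragraph{Weighted Basis Pursuit.} Given weights $w\in[0,1]^m$, our decoder solves the convex program
\begin{equation}\label{eq:bp}
\text{minimize}\quad\sum_{i=1}^mw_i\,|y_i-f(a_i)|\qquad\text{subject to}\quad f\in\K .
\end{equation}
Let $d_i=|c_i-f(a_i)|$ be the errors of an optimum. As in~\cite{KQS23}, the set $S$ must be dominant for these errors: it carries at least half of $\sum_iw_id_i$. With uniform weights, refutability rules out dominance only for error vectors of large total mass. We need to rule it out even for a single wrong equation. We therefore look for weights, most of them close to $1$, under which a random $S$ dominates only negligible error vectors.

\paragraph{The dual problem.} By the minimax theorem, such weights exist unless there is a \emph{strategy} $S\mapsto d(S)$ that dominates many coordinates on average. Here coordinate $i$ is dominated, roughly, if $d_i(S)$ is larger by a constant factor in expectation when $i\in S$ than when $i\notin S$. If each $d_i(S)$ stayed within a constant factor of its mean, we could rescale $d(S)$ into a point of $\K$ that correlates with the random set $S$, contradicting refutability. The obstacle is that $d_i(S)$ may be huge on a rare event and zero otherwise.

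\paragraph{Few disjoint heavy sets.} We remove these spikes by revealing $S$ only on a block $B$ and averaging over the rest. For $i\in B$, this preserves the correlation of $d_i$ with the event $i\in S$. Call a block \emph{heavy} for $i$ if the spikes of $d_i$ survive the averaging. We show that only $O(\log m)$ heavy blocks can be pairwise disjoint, for constant $\rho$ and $\delta$. In a random partition into a somewhat larger number of blocks, the block containing $i$ is therefore unlikely to be heavy for $i$. This is the counting step of~\cite{KQS23}, with relative entropy in the role that rank plays there.

\subsection{Refutable Sets}
It remains to choose $\T$. For sparse equations we take a Hamming ball, and refutability follows from the Kikuchi matrix method of~\cite{WAM19,GKM22,HKM23}. For general equations we record a run of the Blum--Kalai--Wasserman algorithm~\cite{BKW03} on short sums of the $a_i$, and let $\T$ consist of all vectors that occur. Each round of that algorithm then becomes one application of the Cauchy--Schwarz inequality inside $\K$.

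\section{Related Work}
\paragraph{Comparison to [Guruswami-Hsieh-Kothari-Manohar, FOCS'23].} The closest work is~\cite{GHKM23}. From it we take the reduction from CSPs to noisy XOR, and the plan of denoising most equations exactly before solving a linear system. Its algorithm uses expander decomposition and relative spectral approximation to certify that the planted solution is unique. These tools lose powers of the logarithm of the matrix dimension, which become powers of $\ell$ for matrices of dimension $n^{\Theta(\ell)}$. That paper contrasts its relative bounds with the absolute bounds that suffice for refutation. Theorem~\ref{thm:main} shows that absolute bounds also suffice for search, once the equations are reweighted.

\paragraph{Random planted CSPs.} Feldman, Perkins and Vempala~\cite{FPV15} treat random hypergraphs in polynomial time. Basu, Hsieh, Lin and Manohar~\cite{BHLM25} obtain the full trade-off in that setting by approximating $x^*$ and then correcting the approximation. In our setting, $x^*$ itself need not be approximable. For $k=2$, random noise on general graphs is studied in~\cite{ABBS14,MMV15}.

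\paragraph{Refutation and learning.} Barak and Moitra~\cite{BM16} interpreted refutation as a bound on the Rademacher complexity of a relaxation, which is the viewpoint of Definition~\ref{def:refutable}; see also~\cite{KL18}. Such bounds give improper predictors with small average error. They do not by themselves give an assignment.

\paragraph{Noisy parities.} Blum, Kalai and Wasserman~\cite{BKW03} learn noisy parities with $2^{O(n/\log n)}$ time and samples. Lyubashevsky~\cite{Lyu05} reduced the number of samples to $n^c$, in time $2^{O(n/\log\log n)}$, for uniformly random $a_i$. Kopparty and Saraf~\cite{KS10} allow worst-case errors in a random code. Kalai, Mansour and Verbin~\cite{KMV08} allow arbitrary distributions and agnostic noise, with an improper learner and $2^{O(n/\log n)}$ samples. Section~\ref{sec:dense} uses the short sums of~\cite{Lyu05}, and it pairs within buckets so that the correlation squares, as in~\cite{KMV08}.

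\paragraph{Reweighting.} Changing the density before sampling is classical for subspaces of $\ell_1$~\cite{Tal90,CP15}. Brakensiek and Guruswami~\cite{BG25} combine a minimax argument with entropy to sparsify nonlinear codes in terms of their non-redundancy. Our weights serve a similar purpose for a convex set, of which we know little beyond its Rademacher complexity.

\section{Proof of the Decoding Guarantee}
In this section we prove Theorem~\ref{thm:main}. Enlarging $S$ only helps the adversary, so we assume that each index lies in $S$ with probability exactly $(1-\rho)/2$. Let $\xi_i=1$ for $i\in S$ and $\xi_i=-1$ otherwise. Then $\E\xi_i=-\rho$, and each value of $\xi_i$ has probability at least $1/4$.

The set $\K$ is compact and convex, and its members satisfy $|f|\le1$. By the Schur product theorem, $\K$ is closed under pointwise products. It follows that
\begin{equation}\label{eq:exp}
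e^{-\tau(1-f)}=\sum_{j\ge0}\frac{e^{-\tau}\tau^j}{j!}\,f^j\ \in\ \K\qquad\text{for all }f\in\K\text{ and }\tau>0 .
\end{equation}

\subsection{A Necessary Condition for a Decoding Error}
Define the set of error vectors
\[
\D\coloneqq\{(1-f(a_i))_{i\in[m]}:f\in\K\}\subseteq[0,2]^m .
\]
It is compact and convex, and it contains $0$. We measure the dominance of $S$ under weights $w$ by
\[
\Gamma_S(w)\coloneqq\max_{d\in\D}\sum_{i=1}^mw_iz_id_i\ \ge0,\qquad\text{where }z_i\coloneqq\xi_i+\rho/2 .
\]
This quantity depends on neither $x^*$ nor $y$.

\begin{lemma}\label{lemma:necessary}
Suppose that $\Gamma_S(w)<\rho/8$, and that $f\in\K$ solves~\eqref{eq:bp} up to an additive error of $\rho/8$. Then $f(a_i)$ has sign $c_i$ for every $i$ with $w_i\ge1/2$.
\end{lemma}

\begin{proof}
Let $\chi$ be the character of $x^*$, and let $d_i=1-c_if(a_i)$. Since $f\chi\in\K$, we have $d\in\D$. Note that $|y_i-f(a_i)|=1-y_if(a_i)$. Comparing the objective values of $f$ and $\chi$ thus gives $\sum_iw_iy_ic_id_i\le\rho/8$. Since $y_ic_i\ge-\xi_i$, we get $\sum_iw_i\xi_id_i\ge-\rho/8$. Therefore
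\[
\frac\rho2\sum_iw_id_i\le\Gamma_S(w)+\frac\rho8<\frac\rho4 .
\]
If $w_i\ge1/2$, this forces $d_i<1$, that is, $c_if(a_i)>0$.
\end{proof}

\subsection{A Constraint on Disjoint Heavy Sets}
Fix an index $i$ and a nonnegative function $g$ of $\xi$ with $\E g=1$. For $B\subseteq[m]\setminus\{i\}$, write $g_B\coloneqq\E[g\mid\xi|_{B\cup\{i\}}]$. We call $B$ \emph{$\kappa$-heavy for $(g,i)$} if $\E\big[g_B\ind{g_B\ge32}\big]>\kappa$.

\begin{lemma}\label{lemma:heavy}
If $g\le e^L$, then at most $L/\kappa$ members of any family of pairwise disjoint subsets of $[m]\setminus\{i\}$ are $\kappa$-heavy for $(g,i)$.
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the law of $\xi$, and let $\mathbb P'$ have density $g$ with respect to $\mathbb P$. Define
\[
H(B)\coloneqq\E\big[g_B\log(g_B/g_\emptyset)\big].
\]
This is the relative entropy between the laws of $\xi|_B$ under $\mathbb P'(\cdot\mid\xi_i)$ and under $\mathbb P$, averaged over $\xi_i\sim\mathbb P'$. Relative entropy with respect to a product measure is superadditive over disjoint sets of coordinates. So, for pairwise disjoint sets $B_1,\ldots,B_q$,
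\[
\sum_{j=1}^qH(B_j)\le H([m]\setminus\{i\})\le\E[g\log g]\le L .
\]

It remains to show that a heavy set has $H(B)>\kappa$. Since $\E g_B=\E g_\emptyset$,
\[
H(B)=\E\big[g_B\log(g_B/g_\emptyset)-g_B+g_\emptyset\big],
\]
and the integrand is nonnegative. Both values of $\xi_i$ have probability at least $1/4$, so $g_\emptyset\le4$. On the event $g_B\ge32$, the integrand is therefore at least $(\log8-1)g_B\ge g_B$.
\end{proof}

\subsection{Bounding the Number of Dominated Coordinates}
The next lemma is the main step of the proof.

\begin{lemma}\label{lemma:dominated}
Assume the hypothesis of Theorem~\ref{thm:main}. Let $\theta\in(0,1)$ and $L=\log(4/\theta)$. For every map $S\mapsto d(S)\in\D$, the number of indices $i$ with $\E[z_id_i(S)]\ge\theta$ is $O(m_0L^2/\rho)$.
\end{lemma}

\begin{proof}
Each such index has $\mu_i\coloneqq\E d_i\in[\theta/2,2]$. Split these indices into $O(L)$ classes, such that within each class all $\mu_i$ lie in one interval $[\lambda,2\lambda]$. Fix a class $J$, and set $\kappa=\rho/8$ and $q=\lceil2L/\kappa\rceil$. It suffices to prove $|J|<2qm_0$. Suppose otherwise.

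\paragraph{Find a block that is not heavy.} For $i\in J$, the function $g^{(i)}\coloneqq d_i/\mu_i$ has mean $1$ and is at most $e^L$. Assign each element of $J$ to one of $q$ blocks $B_1,\ldots,B_q$, uniformly and independently. Condition on the assignment of $J\setminus\{i\}$. By Lemma~\ref{lemma:heavy}, at most $q/2$ of the sets $B_j\setminus\{i\}$ are $\kappa$-heavy for $(g^{(i)},i)$. Hence $i$ joins a non-heavy one with probability at least $1/2$.

Fix a partition in which this happens for at least half of $J$. Then some block $B$ has a subset $B'$ of size at least $|J|/(2q)\ge m_0$ such that, for every $i\in B'$, the set $B\setminus\{i\}$ is not $\kappa$-heavy for $(g^{(i)},i)$.

\paragraph{Average and truncate.} Let $\bar d\coloneqq\E[d\mid\xi|_B]$, which takes values in $\D$ by convexity. Let $\bar\xi_i\coloneqq\xi_i+\rho=z_i+\rho/2$. This variable is centered, and $|\bar\xi_i|\le2$. For $i\in B'$,
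\[
\E[\bar\xi_i\bar d_i]=\E[\bar\xi_id_i]=\E[z_id_i]+\frac{\rho\mu_i}2\ge\frac{\rho\mu_i}2 .
\]
Define $t_i\coloneqq\min\{\bar d_i/(64\lambda),1\}$. Since $64\lambda\ge32\mu_i$, we have
\[
0\le\bar d_i-64\lambda t_i\le\bar d_i\,\ind{\bar d_i\ge32\mu_i}.
\]
The right-hand side has expectation at most $\kappa\mu_i$, because $B\setminus\{i\}$ is not heavy. Hence
\begin{equation}\label{eq:corr}
\E[\bar\xi_it_i]\ge\frac{\mu_i(\rho/2-2\kappa)}{64\lambda}\ge\frac\rho{256}\qquad\text{for every }i\in B'.
\end{equation}

\paragraph{Contradict refutability.} For each value of $\xi|_B$, choose $\bar f\in\K$ with $\bar d_i=1-\bar f(a_i)$ for all $i$. By~\eqref{eq:exp}, the function $F\coloneqq\exp(-(1-\bar f)/(64\lambda))$ lies in $\K$. Let $\phi(u)$ equal $1$ for $u\le1/e$, equal $\log(1/u)$ on $[1/e,1]$, and equal $0$ for $u\ge1$. Then $\phi$ is $e$-Lipschitz and $t_i=\phi(F(a_i))$.

Let $\alpha$ witness that $B'$ is $(\rho/2000)$-refutable, and let $\xi'$ be an independent copy of $\xi$. By~\eqref{eq:corr} and symmetrization,
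\[
\frac\rho{256}\le\E\max_{f\in\K}\sum_{i\in B'}\alpha_i\bar\xi_i\,\phi(f(a_i))\le\E\max_{f\in\K}\sum_{i\in B'}\alpha_i\sigma_i|\xi_i-\xi'_i|\,\phi(f(a_i)).
\]
The contraction lemma~\cite[Lemma 26.9]{SB14} states that $\E\sup_{u\in U}\sum_i\sigma_i\phi_i(u_i)\le A\cdot\E\sup_{u\in U}\sum_i\sigma_iu_i$ for every bounded set $U$ of vectors and all $A$-Lipschitz functions $\phi_i$. We apply it conditionally on $\xi$ and $\xi'$, with $u_i=\alpha_if(a_i)$ and $A=2e$. This bounds the last expectation by $2e\rho/2000<\rho/256$, a contradiction.
\end{proof}

\subsection{Choosing the Weights}
Set $\nu\coloneqq32m/(\rho\delta)$, and define the convex function
\[
\Lambda(w)\coloneqq\sum_{i=1}^m(1-w_i)+\nu\,\E_S\Gamma_S(w),\qquad w\in[0,1]^m .
\]

\begin{lemma}\label{lemma:weights}
Under the hypothesis of Theorem~\ref{thm:main}, $\min_w\Lambda(w)=O\big(\frac{m_0}\rho\log^2\frac m{\rho\delta}\big)$.
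\end{lemma}

\begin{proof}
We have $\Lambda(w)=\max\sum_i\big(1-w_i+w_i\nu\E[z_id_i(S)]\big)$, where the maximum is over all maps $S\mapsto d(S)\in\D$. These maps form a compact convex set, and the sum is affine in each of $w$ and $d(\cdot)$. By the minimax theorem,
\[
\min_w\Lambda(w)=\max_{d(\cdot)}\sum_{i=1}^m\min\big\{1,\ \nu\E[z_id_i(S)]\big\}.
\]
Take $\theta=1/(\nu m)$. The indices with $\E[z_id_i]<\theta$ contribute at most $1$ in total. Each other index contributes at most $1$, and Lemma~\ref{lemma:dominated} bounds their number.
\end{proof}

\begin{algorithm2e}[h]
\caption{Reweighted Basis Pursuit}\label{algo:main}
\KwIn{Vectors $a_1,\ldots,a_m$, labels $y$, the set $\T$, parameters $\rho$ and $\delta$.}
Using simulated copies of $S$, find $w\in[0,1]^m$ with $\Lambda(w)\le\min\Lambda+1$\;
$G\gets\{i:w_i\ge1/2\}$\;
Find $f\in\K$ that solves~\eqref{eq:bp} up to an additive error of $\rho/8$\;
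Solve the $\F_2$-linear system $\{(-1)^{\langle a_i,\hat x\rangle}=\mathrm{sgn}\,f(a_i):i\in G\}$\;
\Return $G$ and $\hat x$\;
\end{algorithm2e}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Optimizing a linear function over $\K$ is a bounded semidefinite program. It is strictly feasible, since the indicator function of $0$ gives the identity matrix. So we can find feasible near-optimal points in polynomial time.

We implement the first line by projected stochastic subgradient descent~\cite[Chapter 14]{SB14}. At a point $w$, sample $S$ and find $d\in\D$ that attains $\Gamma_S(w)$ up to $\delta/(4\nu)$. The vector $(\nu z_id_i-1)_{i\in[m]}$ has norm $O(\nu\sqrt m)$, and its expectation is a $(\delta/4)$-approximate subgradient of $\Lambda$ at $w$. The cube has diameter $\sqrt m$. After $O((\nu m/\delta)^2)$ steps, the average iterate therefore has expected excess value at most $\delta/2$. By Markov's inequality, the first line succeeds with probability at least $1-\delta/2$.

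Suppose that it does. Then $m-|G|\le2\Lambda(w)$, which Lemma~\ref{lemma:weights} bounds as required. We also have $\Lambda(w)\le\Lambda(0)+1\le2m$. Since $w$ is independent of the true set $S$,
\[
\Pr[\Gamma_S(w)\ge\rho/8]\le\frac{16m}{\rho\nu}=\frac\delta2 .
\]
Outside this event, Lemma~\ref{lemma:necessary} shows that $x^*$ satisfies the linear system in the fourth line. Every solution $\hat x$ then agrees with $x^*$ on the equations in $G$.
\end{proof}

\section{Solving Planted CSPs and Decoding General Codes}
We now verify the hypothesis of Theorem~\ref{thm:main} for two choices of $\T$, and deduce the other theorems.

\subsection{Preliminaries}
For $f\in\K$, vectors $u_j\in\T$ and real numbers $\beta_j$, positive semidefiniteness and $0\in\T$ give
\begin{equation}\label{eq:cs}
\Big(\sum_j\beta_jf(u_j)\Big)^2\le\sum_{j,j'}\beta_j\beta_{j'}f(u_j+u_{j'}).
\end{equation}
We also use two standard inequalities. For symmetric $N\times N$ matrices $A_i$, the matrix Khintchine inequality~\cite[Theorem 4.6.1]{Tro15} states that $\E\lambda_{\max}(\sum_i\sigma_iA_i)\le(2\|\sum_iA_i^2\|\log N)^{1/2}$. For a polynomial $p$ of degree at most $D$, Bonami's lemma~\cite[Chapter 9]{OD14} states that $\E p(\sigma)^4\le9^D(\E p(\sigma)^2)^2$.

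The following lemma is a variant of the degree normalization in~\cite{HKM23}.

\begin{lemma}\label{lemma:matrix}
Let $A_i$ be symmetric $N\times N$ matrices. Let $r_i(u)$ be the $\ell_1$ norm of row $u$ of $A_i$, and let $V=\sum_{i,u}r_i(u)^2$. With $X$ ranging over positive semidefinite matrices with unit diagonal,
\[
\E\max_X\Big\langle\sum_i\sigma_iA_i,X\Big\rangle\le\sqrt{8NV\log N}.
\]
\end{lemma}

\begin{proof}
We may assume $V>0$. By Cauchy--Schwarz, $\|A_ix\|_2^2\le\sum_{u,v}r_i(u)|A_i(u,v)|x_v^2$ for all $x$. Hence $\sum_iA_i^2\preceq\Delta$ for a nonnegative diagonal matrix $\Delta$ of trace $V$. Let $\Delta'=\Delta+(V/N)I$ and $A_i'=\Delta'^{-1/2}A_i\Delta'^{-1/2}$. Then $\sum_iA_i'^2\preceq(N/V)I$. For every $X$, the inner product in the statement is at most $\mathrm{tr}(\Delta')\,\lambda_{\max}(\sum_i\sigma_iA_i')$, and $\mathrm{tr}(\Delta')=2V$. Now apply the matrix Khintchine inequality.
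\end{proof}

\subsection{Sparse Equations}
The next lemma is essentially the refutation theorem of~\cite{GKM22,HKM23}, and we follow their decomposition and their Kikuchi matrices. We give a proof because we need the bound over $\K$ and with repeated equations.

\begin{lemma}\label{lemma:sparse}
Let $2k\le\ell\le n$ and $\eps\in(0,1)$, and let $\T$ be the Hamming ball of radius $\ell$. If every $a_i$ has weight at most $k$, then every set $B$ of size at least
\[
m_0=A'_k\,\eps^{-4}\,n(n/\ell)^{k/2-1}\log(2n/\ell)
\]
is $\eps$-refutable, where $A'_k$ is a sufficiently large constant.
\end{lemma}

\begin{proof}
If $a_i=0$ for some $i\in B$, put all the weight on $i$. Otherwise, keep at least $m_0/k$ indices whose vectors have a common weight $k'\in[k]$. Let $C_i$ be the support of $a_i$. Set $p=\ell/n$, $K=\lceil2/\eps^2\rceil$ and $s_j=K\lceil p^{j-k'/2}\rceil$.

\paragraph{Form groups.} For $j=k',k'-1,\ldots,1$, do the following. While some $j$-set $U$ lies in the supports of at least $s_j$ remaining indices, remove $s_j$ of them as a \emph{group} of level $j$ with core $U$. At most $ns_1\le2Kn(n/\ell)^{k/2-1}$ indices are never removed. So some level $j$ contains $M\ge m_0/(2k^2)$ indices, and we take $\alpha$ uniform on them. Write $s=s_j$. For every $z\ge0$, a set of size $j+z$ lies in at most $s_{j+z}$ supports from any one group of level $j$.

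Write $i\sim i'$ if $i$ and $i'$ are distinct members of one group of level $j$. By Cauchy--Schwarz over the $M/s$ groups and by~\eqref{eq:cs},
\begin{equation}\label{eq:groups}
\Big(\frac1M\sum_i\sigma_if(a_i)\Big)^2\le\frac1s+\frac{Y_f}{Ms},\qquad Y_f\coloneqq\sum_{i\sim i'}\sigma_i\sigma_{i'}f(a_i+a_{i'}),
\end{equation}
where the last sum is over ordered pairs. Let $Y_f^R$ be the part of $Y_f$ with $i\in R$ and $i'\notin R$. For a uniformly random set $R$ of indices, $Y_f=4\E_RY^R_f$. We fix $R$ and the signs outside $R$, and bound $\E\max_fY_f^R$ over the remaining signs.

\paragraph{Build the Kikuchi matrices.} Take two disjoint copies of $[n]$, and index rows and columns by the $N=\binom{2n}\ell$ subsets of size $\ell$ of their union. Let $h=k'-j$. For $i\sim i'$ with core $U$, let $W_{ii'}$ consist of $C_i\setminus U$ in the first copy and $C_{i'}\setminus U$ in the second. Call $u$ \emph{active} for $(i,i')$ if $u\cap W_{ii'}$ has exactly $h$ elements, of which $\lfloor h/2\rfloor$ or $\lceil h/2\rceil$ lie in the first copy. In that case $u\triangle W_{ii'}$ is also an active $\ell$-set. The fraction $\gamma$ of active sets is the same for all pairs. Considering a single value of $u\cap W_{ii'}$ gives
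\[
\gamma\ge\Big(\frac{\ell-h}{2n}\Big)^h\Big(\frac{2n-\ell-h}{2n}\Big)^h\ge(p/16)^h .
\]
For $i\in R$, define the symmetric matrix
\[
A_i\coloneqq\sum_{i'\notin R,\ i'\sim i}\sigma_{i'}\sum_{u\text{ active for }(i,i')}e_ue_{u\triangle W_{ii'}}^\top .
\]
Let $\pi(u)\in\T$ be the sum modulo $2$ of the indicator vectors of the two halves of $u$. The matrix $X_{uv}=f(\pi(u)+\pi(v))$ is positive semidefinite with unit diagonal. Since $\pi(u)+\pi(u\triangle W_{ii'})=a_i+a_{i'}$, we have $\gamma N\,Y^R_f=\langle\sum_{i\in R}\sigma_iA_i,X\rangle$.

\paragraph{Bound the row norms.} Let $u$ be a uniformly random set that is active for $(i,i')$, and condition on $u\cap W_{ii'}$. Let $g\ge(h-1)/2$ be the number of elements of this intersection in the second copy. If $u$ is active for $(i,i'')$, then it contains exactly $g$ elements of the second copy of $C_{i''}\setminus U$. Let $Z$ be the set of those elements that lie in $W_{ii'}$, and let $z=|Z|$.

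There are at most $2^k$ choices of $Z$, and each is compatible with at most $s_{j+z}$ indices $i''$. The other $g-z$ elements lie outside $W_{ii'}$, and $u$ contains such elements with probability at most $2^kp^{g-z}$. Since $j+g\ge k'/2+(j-1)/2\ge k'/2$, we have
\[
s_{j+z}\,p^{g-z}\le2K\max\{1,p^{j+g-k'/2}\}=2K .
\]
So the expected number of indices $i''\sim i$ for which $u$ is active is at most $2\cdot4^kK$. Summing over $(i,i')$ and $u$ gives $V\le2\cdot4^kK\cdot Ms\gamma N$ in Lemma~\ref{lemma:matrix}. That lemma and~\eqref{eq:groups} yield
\[
\Big(\E\max_{f\in\K}\frac1M\sum_i\sigma_if(a_i)\Big)^2\le\frac1s+16\cdot2^k\sqrt{\frac{K\log N}{Ms\gamma}} .
\]
Here $1/s\le\eps^2/2$, $s\gamma\ge16^{-k}Kp^{k/2}$ and $\log N\le\ell\log(2en/\ell)$. Since $\ell p^{-k/2}=n(n/\ell)^{k/2-1}$, the right-hand side is at most $\eps^2$ when $A'_k$ is large enough.
\end{proof}

\subsection{General Equations}\label{sec:dense}
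\begin{lemma}\label{lemma:dense}
Fix $c>1$ and let $m=\lceil n^c\rceil$. Given any $a_1,\ldots,a_m\in\F_2^n$, we can construct, in expected time $2^{O(n/\log\log n)}$, a set $\T$ of size $2^{O(n/\log\log n)}$ such that
\[
\E\max_{f\in\K(\T)}\frac1m\sum_{i=1}^m\sigma_if(a_i)\le2^{-\Omega(\sqrt{\log n}/\log\log n)} .
\]
\end{lemma}

\begin{proof}
Let $n$ be large. Set $r=\lfloor\frac12\log_2\log_2n\rfloor$, $b=\lceil n/r\rceil$ and $s=2^{\lceil b/r\rceil}$. Split the $n$ coordinates into $r$ segments of length at most $b$. Let $t$ be the least power of two that is at least $8b/((c-1)\log_2n)$, and let $D=2^rt=O(b/\sqrt{\log n})$. For $I\subseteq[m]$, write $a(I)=\sum_{i\in I}a_i$.

We build lists $\cL_0,\ldots,\cL_r$ of subsets of $[m]$, with repetitions allowed, that have three properties:
\begin{itemize}
\item Each $I\in\cL_j$ has size at most $2^jt$, and $a(I)$ vanishes on the first $j$ segments.
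\item $2^{8b}\le|\cL_j|\le m^ts^j$.
\item The \emph{collision probability} of $\cL_j$, meaning the probability that two independent uniform entries are equal as sets, is at most $\kappa\coloneqq2^{-7b}$.
\end{itemize}

\paragraph{Construct the lists.} For each tuple in $[m]^t$, the list $\cL_0$ contains the set of indices that occur in it an odd number of times. Its collision probability is at most $(2t-1)!!/m^t\le(2t/m)^t\le2^{-8b}$, so it has all three properties.

Given $\cL_j$ of length $N$, sort its entries into at most $2^b$ buckets according to the value of $a(I)$ on segment $j+1$. Discard the buckets with fewer than $2^{-2b}N$ entries. Order each remaining bucket at random and cut it into cells of size $s$, discarding the remainder. In total we discard at most a $2^{1-b}$ fraction of the entries. Let $\cL_{j+1}$ contain $I\triangle I'$ for every ordered pair of distinct entries in a common cell. Its length $N'$ lies in $[Ns/4,Ns]$, and the first two properties hold.

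We bound the expected collision probability of $\cL_{j+1}$. Pairs of new entries that share a parent contribute at most $4s/N'\le16/N$. Any other collision comes from four distinct entries of $\cL_j$ with empty symmetric difference. By Bonami's lemma, the number of such quadruples is at most
\[
\E\Big(\sum_{I\in\cL_j}\sigma_I\Big)^4\le9^D(\kappa N^2)^2 .
\]
For a given quadruple, the first two entries share a cell and the last two share a cell with probability at most $(2s\cdot2^{2b}/N)^2$. The expected collision probability is therefore at most
\[
\frac{16}N+64\cdot9^D2^{4b}\kappa^2\le\frac\kappa2,
\]
where we used $D=o(b)$. So the third property holds with probability at least $1/2$. We repeat the round until it does.

Let $\T$ consist of all sums of at most $t$ of the $a_i$, together with $a(I)$ for every entry $I$ of every list. The size of $\T$ and the expected running time are $2^{O(b)}$.

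\paragraph{Square the correlation.} Fix $\sigma$ and $f\in\K$. Let $\beta=\frac1m\sum_i\sigma_if(a_i)$, and let $\beta_j$ be the average of $\sigma_If(a(I))$ over $\cL_j$. Applying~\eqref{eq:cs} to tuples of length $1,2,4,\ldots,t/2$ gives $\beta^t\le\beta_0$.

Next, apply~\eqref{eq:cs} to each cell. The square of the average over a cell is at most $2/s$ plus the average over the new entries that the cell produces. The discarded entries change $\beta_j^2$ by at most $2^{3-b}\le1/s$. By convexity, $\beta_j^2\le\beta_{j+1}+3/s$. If $0\le u\le1$ and $u\le v+\zeta$ with $\zeta\ge0$, then $u^2\le v^2+2\zeta$. Induction on $j$ now gives
\[
\beta^D\le\beta_r+3\cdot2^r/s .
\]

Every $I\in\cL_r$ has $a(I)=0$, so $\beta_r$ does not depend on $f$. Its expectation is the fraction of empty sets in $\cL_r$, which is at most $\sqrt\kappa$. Hence $\E\max_f\beta^D\le s^{-1/2}$. As $D$ is even, Jensen's inequality gives $\E\max_f\beta\le s^{-1/(2D)}=2^{-\Omega(\sqrt{\log n}/r)}$.
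\end{proof}

\subsection{Completing the Proofs}
\begin{proof}[Proof of Theorem~\ref{thm:xor}]
Apply Theorem~\ref{thm:main} with the set $\T$ and the bound $m_0$ from Lemma~\ref{lemma:sparse}, taking $\eps=\rho/2000$. The running time follows from $|\T|=n^{O(\ell)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
For $T\subseteq[k]$, let $\hat Q(T)=\E_{v\sim Q}v_T$, so that $Q(v)=2^{-k}\sum_T\hat Q(T)v_T$. Set $\rho=\eps/2^{k+3}$, and call a nonempty set $T$ \emph{large} if $|\hat Q(T)|\ge\rho$. We may assume that we know the large sets and the signs of their coefficients: there are at most $3^{2^k}$ possibilities, and we can try them all and return the best assignment found.

Fix a large set $T$. The label $\mathrm{sgn}(\hat Q(T))\,b^{(i)}_T$ differs from the parity $(x^*|_{C_i})_T$ with probability at most $(1-\rho)/2$, independently over $i$. This is an instance of Problem~\ref{prob:xor}. Apply Theorem~\ref{thm:xor} to each large $T$, with $\delta=1/(2^{k+1}m)$, and let $G$ be the intersection of the returned sets. The hypothesis gives $m\ge\max\{n,1/\eps\}$. So, with probability at least $1-1/(2m)$, we learn all the large parities of every constraint in $G$, and
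\[
m-|G|=O_k\big(\eps^{-5}n(n/\ell)^{k/2-1}\log^3m\big)\le\eps m/2 .
\]
Use Gaussian elimination to find one assignment $x$ with all these parities.

For $i\in G$, the pattern $v'=b^{(i)}\odot x|_{C_i}$ satisfies $v'_T=v^{(i)}_T$ for every large $T$. Hence $|Q(v')-Q(v^{(i)})|\le2\rho$. If $Q(v^{(i)})>2\rho$, then $Q(v')>0$, and $x$ satisfies constraint $i$. Finally, $\Pr[Q(v^{(i)})\le2\rho]\le2^{k+1}\rho=\eps/4$. By a Chernoff bound, this event occurs for at most $\eps m/2$ indices, except with probability $e^{-\eps m/12}\le1/(2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Construct $\T$ by Lemma~\ref{lemma:dense}, and let $\eps_0$ be the bound in that lemma. For any $B\subseteq[m]$, Jensen's inequality over the signs outside $B$ gives $\E\max_f\sum_{i\in B}\sigma_if(a_i)\le\eps_0m$. So every set of size at least $m_0=\lceil2000\eps_0m/\rho\rceil$ is $(\rho/2000)$-refutable, with uniform weights. Now apply Theorem~\ref{thm:main} with $\delta=1/m$. The factor $\log^2m$ is absorbed into the exponent.
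\end{proof}

\section{Discussion and Open Problems}
\subsection{Fewer Logarithms?}
Lemma~\ref{lemma:dominated} loses one logarithm to the scales of $\E d_i$ and another to the number of blocks. As a result, Theorem~\ref{thm:csp} says nothing when $m=Kn$ for a large constant $K$. Can such instances be solved in time $2^{\gamma n}$, with $\gamma\to0$ as $K\to\infty$? We have also not tried to optimize the dependence on $\rho$.

\subsection{Beyond Linear Equations over $\F_2$?}
Lemma~\ref{lemma:dominated} uses only convexity, the closure property~\eqref{eq:exp} and refutability. Linearity enters elsewhere in two ways. It makes $\D$ independent of the planted solution, so that the weights can be found by simulation, and it lets us finish by Gaussian elimination. Both features are available over other finite abelian groups. It would be interesting to find substitutes for them in planted problems that have no group structure.

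\end{document}
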